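\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\par\noindent{\it Proof.} }{\hfill$\square$\par\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Fp{\mathbb{F}_p}
\def\DD{\mathbb{D}}
\def\kk{\mathbf{k}}
\def\G{\Gamma}
\def\LL{\mathcal{L}}
\def\Ch{\mathsf{Chains}}
\def\Cube{\mathsf{Cube}}
\def\PaB{\mathsf{PaB}}
\def\BB{\mathsf{Bar}}
\def\T{\mathsf{T}}
\def\N{\mathsf{N}}
\def\D{\mathsf{D}}
\def\grt{\mathfrak{grt}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{\bf Minkowski Numbers and\\ Formality of the Little Discs Operads}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The chain operad of little $d$-discs, $d\ge2$, is formal over the rational numbers but not over the integers. We determine exactly which denominators formality requires. There is a formality morphism whose part of degree $j(d-1)$ has, in all arities at once, the Minkowski number $M(j)=2,24,48,5760,\dots$ as a common denominator. No formality morphism does better for any $j$. In particular, the best possible $p$-adic radius of convergence of a formality morphism is $p^{-p/(p-1)^2}$ in every dimension.
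\end{abstract}

\section{Introduction}

Formality of the little discs operad $C_d$ was discovered in connection with deformation quantization. Tamarkin [T] proved it for $d=2$ using a Drinfeld associator. Kontsevich [K, Theorem 2] proved it over $\R$ for all $d$ using integrals over configuration spaces, and the details were supplied in [LV]. The theorem holds over $\Q$ as well [GNPR], [FW]. It turns every Poisson algebra with a bracket of degree $d-1$ into an algebra over a resolution of the chains on $C_d$.

Like the exponential series, this procedure needs denominators. Formality fails over $\Fp$, already because of the action of the symmetric group in arity $p$ [CH1, Remark 6.9]. It survives in degrees up to $(p-2)(d-1)$. This was proved by Cirici and Horel [CH1] for $d=2$, and by Boavida de Brito and Horel [BH] in general. Their results locate the first appearance of a prime in the denominators. Here we find its exponent in every degree.

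The answer does not depend on $d$. In degree $j(d-1)$ the optimal denominator is
\begin{equation}\label{mink}
M(j)=\prod_{p\ \mathrm{prime}}p^{\,\lfloor\frac{j}{p-1}\rfloor+\lfloor\frac{j}{p(p-1)}\rfloor+\lfloor\frac{j}{p^2(p-1)}\rfloor+\cdots}.
\end{equation}
Minkowski [Mi] found this number as the least common multiple of the orders of the finite subgroups of $GL_j(\Q)$.

The closest earlier work on denominators is that of Alekseev, Podkopaeva and \v Severa [APS]. For each $p$ they construct a $p$-adic associator with the denominators (\ref{mink}), and they obtain a rational associator with somewhat larger ones. They also ask whether the $p$-adic estimate is optimal, and show for odd $p$ that it is so in degree $p-1$. Their $p$-adic associators are the arithmetic input of our construction. For $d=2$ and one prime at a time, our upper bound is essentially their theorem inserted into Tamarkin's argument. To our knowledge the upper bound for $d\ge3$, its exact form over $\Z$, and the matching lower bound for all $d\ge2$ are new. Other integral aspects of formality are discussed in [V] (on the de Rham side) and in [CH2] (in tame homotopy theory).

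The proof has four steps.

\smallskip
\noindent STEP 1) We glue the $p$-adic associators into a rational one without enlarging the denominators.

\noindent STEP 2) Two points of $\R^2\times\R^{d-2}$ are distinct when they differ in at least one factor. This expresses $C_d$ through configurations in the plane in which some collisions are allowed. The associator acts on these configurations, and the passage to dimension $d$ costs no denominators. The idea of placing the arithmetic on the factor $\R^2$ comes from [BH], where it produces a Galois action on completions of $C_d$.

\noindent STEP 3) We show that \emph{any} formality morphism extends to configurations with collisions, compatibly with diagonal maps and with no new denominators. No compatibility with coproducts is assumed.

\noindent STEP 4) The group $S_p\wr S_k$ acts freely on $k$-tuples of $p$-point configurations away from certain diagonals. Step 3) lets us remove these diagonals, and a trace computation then forces the denominator $p^kk!$. This is exactly the bound attained in Step 2).

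\smallskip
The contents of the sections are as follows.

\noindent Section 2: conventions and the main theorems.

\noindent Section 3: construction of an optimal formality morphism.

\noindent Section 4: the lower bound.

\noindent Section 5: consequences and open questions.

\section{Formality with denominators}

\subsection{Chains, homology and resolutions}

Operads are indexed by non-empty finite sets, so there are no operations of arity zero. Complexes are graded homologically. We write $\Ch$ for normalized singular chains over $\Z$. The shuffle map makes this a functor from topological operads to operads of complexes.

Fix $d\ge2$. As in [K], $C_d$ is the little discs operad with $C_d(1)$ a point. It is weakly equivalent to the little $d$-cubes operad. Put $P=H_*(C_d;\Z)$. By [C], this operad is generated by a product of degree $0$ and a bracket of degree $d-1$. The group $P(V)$ is free abelian and lives in degrees $j(d-1)$ with $0\le j\le|V|-1$, and its top part has rank $(|V|-1)!$. We denote the part of degree $j(d-1)$ by $P_j$ and call $j$ the \emph{weight}.

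Choose a cofibrant resolution
$$Q\longrightarrow\Ch(C_d)$$
over $\Z$ by attaching cells of non-negative degree in arities $\ge2$. Then $Q(1)=\Z$, and each $Q(V)$ is a non-negatively graded complex of free abelian groups. All results hold for every such choice.

Operads of complexes without arity zero form a model category in which all objects are fibrant [H]. Hence a zigzag from $\Ch(C_d)$ to an operad $O$, whose backward arrows are quasi-isomorphisms, gives a morphism $Q\to O$ with the same effect on homology.

\subsection{The main theorems}

Formula (\ref{mink}) can be rewritten as
\begin{equation}\label{val}
v_p(M(j))=k+v_p(k!),\qquad k=\lfloor j/(p-1)\rfloor .
\end{equation}
From (\ref{mink}), (\ref{val}) and $v_p(j!)\le\lfloor j/(p-1)\rfloor$ we get
\begin{equation}\label{div}
M(i)M(j)\mid M(i+j),\qquad 2^j j!\mid M(j).
\end{equation}
In particular
$$P^M:=\bigoplus_{j\ge0}M(j)^{-1}P_j$$
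is a suboperad of $P\otimes\Q$.

\begin{definition}
Let $R$ be a commutative ring and $\lambda\in R$. A $\lambda$-formality over $R$ is a morphism of operads of complexes $F:Q\to P\otimes R$ which induces $x\mapsto x\otimes\lambda^j$ on $P_j\subset H_*(Q)$ for all $j$. A $1$-formality is called a formality morphism.
\end{definition}

Thus the product is preserved and the bracket is multiplied by $\lambda$, which plays the role of the Planck constant. A formality morphism gives a quasi-isomorphism $Q\otimes R\to P\otimes R$.

Let $F$ be a formality morphism over a field $\kk$ of characteristic zero. Write the values of $F$ in integral bases of the groups $P_j(V)$. Denote by $I_j(F)\subset\kk$ the additive group generated by all coordinates of weight $j$, in all arities.

\begin{theorem}\label{main}
Let $d\ge2$.

\noindent 1) There is a formality morphism $F$ over $\Q$ with $I_j(F)=M(j)^{-1}\Z$ for all $j$.

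\noindent 2) For every formality morphism $F$ over a field of characteristic zero, and every $j$, the group $I_j(F)$ contains $1/M(j)$.
\end{theorem}

Extending scalars to $\R$ in part 1) gives Kontsevich's theorem. The result can also be stated in terms of coefficient rings.

\begin{theorem}\label{ring}
Let $d\ge2$, let $R$ be a commutative ring without additive torsion, and let $\lambda\in R$. A $\lambda$-formality over $R$ exists if and only if
$$\lambda^j\in M(j)R\qquad\text{for all }j\ge0 .$$
The condition is necessary also for rings with torsion.
\end{theorem}

\subsection{Graphs and partitions}

Graphs have no loops or multiple edges. A set of vertices is \emph{independent} if it spans no edge. For partitions of a finite set $V$ we write $\rho\le\pi$ if $\rho$ refines $\pi$, and we put $\rk\pi=|V|-|\pi|$. Let $K_V$ be the complete graph on $V$, and let $K_\pi$ be the disjoint union of the complete graphs on the blocks of $\pi$.

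For a graph $\G$ on $V$ and $e\ge0$ put
$$X_e(\G)=\{x\in(\R^e)^V\mid x_u\ne x_v\text{ for every edge }uv\text{ of }\G\}.$$
Each $x\in(\R^e)^V$ partitions $V$ into classes of coinciding points. The configurations with a given partition $\pi$ form the \emph{stratum} of $\pi$. A \emph{lower set} is a set $\LL$ of partitions closed under refinement. The union $O_e(\LL)$ of its strata is open. If $\LL_\G$ consists of the partitions into independent sets, then $X_e(\G)=O_e(\LL_\G)$.

Homotopy colimits are always given by the usual simplicial formula. We use the following standard fact twice.

\begin{lemma}\label{cover}
Let $(Y_i)$ be a diagram of subspaces of $Y$ and inclusions, indexed by a finite poset. Suppose that the $Y_i$ are all open, or are all closed subpolyhedra of a polyhedron $Y$. Suppose that for each non-empty $Y'\subset Y$ the set $\{i\mid Y'\subset Y_i\}$ is empty or has an initial element. Then $\hocolim\Ch(Y_i)\to\Ch(\bigcup Y_i)$ is a quasi-isomorphism.
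\end{lemma}

Indeed, each singular simplex lying in some $Y_i$ contributes the chains of a contractible poset. So the homotopy colimit is quasi-isomorphic to the subcomplex $\sum\Ch(Y_i)$, and excision finishes the argument.

\section{Construction of an optimal formality morphism}

\subsection{A rational associator}

Let $\mathrm{Ass}(\kk)\subset\kk\langle\!\langle a,b\rangle\!\rangle$ be the set of Drinfeld associators with parameter $1$, that is, of group-like solutions of the pentagon and hexagon equations for the braiding $e^{t_{12}/2}$. We need two results.

The first is due to Drinfeld [D, \S5]. The set $\mathrm{Ass}(\Q)$ is non-empty. There is a graded Lie algebra with components $\grt_j\subset\Q\langle a,b\rangle_j$, $j\ge1$, such that $\exp\prod_j(\grt_j\otimes\kk)$ acts freely and transitively on $\mathrm{Ass}(\kk)$. The element $\exp\psi$ acts by the linear operator $\exp(s_\psi)$, where
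$$s_\psi(\Phi)=\Phi\psi+\partial_\psi\Phi$$
and $\partial_\psi$ is the derivation with $\partial_\psi a=[\psi,a]$, $\partial_\psi b=0$. In particular, two associators which agree in degrees $<j$ differ in degree $j$ by an element of $\grt_j\otimes\kk$.

Call a series over $\Q_p$ \emph{bounded} if its part of degree $j$ lies in $M(j)^{-1}\Z_p\langle a,b\rangle$ for all $j$. The second result is that $\mathrm{Ass}(\Q_p)$ contains a bounded element for every prime $p$, including $p=2$ [APS, \S3.2]. (The exponent called $a_p(j)$ there is (\ref{val}).)

The next lemma sharpens the passage from $\Q_p$ to $\Q$ made in [APS, \S4].

\begin{lemma}\label{assoc}
There is $\Phi\in\mathrm{Ass}(\Q)$ whose part of degree $j$ lies in $M(j)^{-1}\Z\langle a,b\rangle$ for all $j$.
\end{lemma}

\begin{proof}
Suppose we have $\Phi\in\mathrm{Ass}(\Q)$ and bounded $\Phi_p\in\mathrm{Ass}(\Q_p)$, one for each $p$, all agreeing with $\Phi$ in degrees $<j$. This is possible for $j=1$. Let $\delta_p\in\grt_j\otimes\Q_p$ be the part of degree $j$ of $\Phi_p-\Phi$, and put $\mathfrak l=\grt_j\cap\Z\langle a,b\rangle$.

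For almost all $p$ the coefficients of $\delta_p$ are $p$-integral, so $\delta_p\in\mathfrak l\otimes\Z_p$. Since $\Q/\Z=\bigoplus_p\Q_p/\Z_p$, there is $\psi\in\grt_j$ such that $\psi_p:=\psi-\delta_p$ lies in $\mathfrak l\otimes\Z_p$ for all $p$.

Replace $\Phi$ by $\exp(s_\psi)\Phi$ and $\Phi_p$ by $\exp(s_{\psi_p})\Phi_p$. Nothing changes in degrees $<j$, and the new series agree in degree $j$. The operator $s_{\psi_p}$ has $p$-integral coefficients and raises degree by $j$. As $r!\,M(i)\mid M(i+rj)$ by (\ref{div}), the new $\Phi_p$ is bounded.

The successive series $\Phi$ stabilize in each degree. Their limit is a rational associator which is bounded at every prime.
\end{proof}

\subsection{Operads indexed by graphs}

Let $\G,\G'$ be graphs on $V,V'$, and let $v\in V$. The graph $\G\circ_v\G'$ is obtained by replacing $v$ with $\G'$ and joining each former neighbour of $v$ to all vertices of $\G'$. This makes graphs into an operad of posets.

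\begin{definition}
A diagram on $V$ assigns an object $A(\G)$ to each graph on $V$, with functorial restriction maps $A(\G)\to A(\G_1)$ for $\G_1\subset\G$. A graph operad consists of diagrams on all $V$, natural in bijections, with a unit and compositions
$$A(\G)\otimes A(\G')\longrightarrow A(\G\circ_v\G')$$
which commute with restrictions and satisfy the operad axioms.
\end{definition}

The basic example is $\Cube_e(\G)$, the space of $V$-tuples of little $e$-cubes in which cubes joined by an edge have disjoint interiors. In this section we identify $\R^e$ with the open unit cube. Taking centres gives a map of diagrams $\Cube_e(\G)\to X_e(\G)$. It is a homotopy equivalence, as one sees by shrinking the cubes. For $e=0$ both spaces are a point if $\G$ has no edges, and are empty otherwise. Such spaces, with a different kind of composition, are studied in [KL].

\subsection{From the plane to dimension $d$}

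The following construction is a version of Dunn's additivity theorem [Du], in the spirit of Berger's complete graph operads [Be]. Put $m=d-2$. Let $\mathcal T(V)$ be the poset of pairs of graphs $(\G,\Delta)$ with $\G\cup\Delta=K_V$. It has an arrow $(\G,\Delta)\to(\G',\Delta')$ when $\G\supset\G'$ and $\Delta\supset\Delta'$. For a graph operad $A$ of simplicial sets put
$$(\T A)(V)_r=\coprod_{(\G_0,\Delta_0)\to\dots\to(\G_r,\Delta_r)}A(\G_0)_r\times\mathrm{Sing}_r\,\Cube_m(\Delta_0).$$
This is the homotopy colimit of $A(\G)\times\Cube_m(\Delta)$ over $\mathcal T(V)$. It is a simplicial operad: substitute the chains of pairs term by term, and compose in both factors. With direct sums and tensor products, the same formula applies to simplicial abelian groups. Spaces are replaced by their singular sets.

By the Eilenberg--Zilber theorem, the chain complex of $\T A(V)$ is naturally quasi-isomorphic to
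$$\hocolim_{(\G,\Delta)\in\mathcal T(V)}A(\G)\otimes\Ch(X_m(\Delta)),$$
where $A(\G)$ now stands for its normalized chains. We write $\T A$ for this expression whenever $A$ is a diagram of complexes on $V$. This is an exact functor of $A$.

\begin{lemma}\label{add}
Taking products of cubes gives a morphism from $\T\Cube_2$ to the little $d$-cubes operad which is an isomorphism on integral homology.
\end{lemma}

\begin{proof}
Products of cubes commute with composition. After passing to centres, apply Lemma \ref{cover} to the open cover of $X_d(K_V)$ by the sets $X_2(\G)\times X_m(\Delta)$. If a subset $Y'$ lies in one of them, its initial index is formed by all edges whose endpoints stay distinct on $Y'$ in $\R^2$, respectively in $\R^m$.
\end{proof}

For a partition $\rho$ of $V$, let $E_\rho$ be the diagram equal to $\Z$ on the graphs containing $K_\rho$, with identity restrictions, and to $0$ on all other graphs.

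\begin{lemma}\label{strata}
1) If a map $A\to A'$ of diagrams of complexes is a quasi-isomorphism on every $K_\pi$, then $\T A\to\T A'$ is a quasi-isomorphism.

\noindent 2) The homology of $\T E_\rho$ is $\Z$, placed in degree $m\rk\rho$.
\end{lemma}

\begin{proof}
Take a chain of lower sets which starts from the empty set and adds all partitions one at a time. Filter $\T A$ by intersecting $X_m(\Delta)$ with the corresponding open sets. Consider a step $\LL=\LL'\cup\{\pi\}$, and put $J_\pi=\Ch(O_m(\LL),O_m(\LL'))$.

If $\Delta$ shares an edge with $K_\pi$, then $X_m(\Delta)$ misses the stratum of $\pi$, and its relative chain complex at this step is zero. Otherwise $X_m(\Delta)$ contains the stratum, and its relative chain complex maps quasi-isomorphically to $J_\pi$ by excision. The pairs of the second kind form a subposet $\mathcal T_\pi$ which no arrow leaves. So this graded piece of $\T A$ is naturally quasi-isomorphic to $(\hocolim_{\mathcal T_\pi}A(\G))\otimes J_\pi$.

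The poset $\mathcal T_\pi$ is the product, over the edges outside $K_\pi$, of the spans
$$(\text{in }\G\text{ only})\longleftarrow(\text{in both})\longrightarrow(\text{in }\Delta\text{ only}).$$
The functor $A(\G)$ sends each left arrow to an identity. The iterated homotopy pushout is therefore its value at the right ends, which is $A(K_\pi)$. Thus the graded piece is naturally quasi-isomorphic to $A(K_\pi)\otimes J_\pi$. This proves 1).

For 2), let $D_\rho\subset(\R^m)^V$ consist of the configurations constant on the blocks of $\rho$. It is a linear subspace of codimension $m\rk\rho$. If $\G\not\supset K_\rho$, then $\Delta$ contains an edge of $K_\rho$, so $X_m(\Delta)$ misses $D_\rho$. The inclusions therefore define a map
$$\T E_\rho\longrightarrow\Ch\bigl((\R^m)^V,(\R^m)^V\setminus D_\rho\bigr).$$
Choose the chain of lower sets to pass through $\{\pi\mid\pi\not\ge\rho\}$, whose open set is the complement of $D_\rho$. Up to quasi-isomorphism, our map on graded pieces is the identity of $J_\pi$ for $\pi\ge\rho$, and is $0\to0$ for the other $\pi$. Hence it is a quasi-isomorphism.
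\end{proof}

\begin{definition}
A diagram $A$ of complexes is local if, for all $\pi$ and $j$, restriction gives an isomorphism
$$H_j(A(K_\pi))\longrightarrow\bigoplus_{\rho\le\pi,\ \rk\rho=j}H_j(A(K_\rho)).$$
\end{definition}

The diagram $\Ch(X_2(\G))$ is local. This is Brieskorn's lemma [Br] for the complex hyperplane arrangement with complement $X_2(K_\pi)$, whose flats correspond to the partitions $\rho\le\pi$.

\begin{lemma}\label{pure}
If $A$ is local, then $H_*(\T A)$ vanishes in degrees not divisible by $d-1$, and there are isomorphisms
$$H_{j(d-1)}(\T A)\cong H_j(A(K_V)),$$
natural in $A$.
\end{lemma}

\begin{proof}
Consider $H_j(A)$ as a diagram of complexes placed in degree $j$. Restriction gives a map
$$H_j(A)\longrightarrow\bigoplus_{\rk\rho=j}H_j(A(K_\rho))\otimes E_\rho$$
which is an isomorphism on every $K_\pi$. Fix generators of the groups $H_*(\T E_\rho)$. By Lemma \ref{strata}, the homology of $\T H_j(A)$ is concentrated in degree $j+mj=j(d-1)$. There it equals $\bigoplus_{\rk\rho=j} H_j(A(K_\rho))\cong H_j(A(K_V))$.

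Only finitely many $j$ contribute. By exactness, $\T\tau_{>j}A$ has homology only in degrees $>j(d-1)$, and $\T\tau_{<j}A$ only in degrees $<j(d-1)$, where $\tau$ denotes canonical truncation. So both maps in
$$\T A\longleftarrow\T\tau_{\ge j}A\longrightarrow\T H_j(A)$$
are isomorphisms on $H_{j(d-1)}$. The same filtration gives the vanishing in the remaining degrees.
\end{proof}

\subsection{Braids and bar complexes}

We now carry out Tamarkin's construction [T] for all graphs, keeping track of lattices.

Let $\Pi(\G)$ be the fundamental groupoid of $\Cube_2(\G)$. Let $\PaB(\G)$ be its full subgroupoid on the iterated composites, with all labellings, of the configuration formed by the left and right halves of the square. Denoting nerves by $\N$, we have morphisms of graph operads
$$\Cube_2\longrightarrow\N\Pi\longleftarrow\N\PaB .$$
They are weak equivalences on every $K_\pi$, because $X_2(K_\pi)$ is a product of configuration spaces of the plane and so is connected and aspherical. By Lemmas \ref{add} and \ref{strata} there is a zigzag of quasi-isomorphisms of operads
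\begin{equation}\label{zig}
\Ch(C_d)\simeq\Ch(\T\N\PaB).
\end{equation}

Consider the ring with generators $t_{uv}=t_{vu}$ of weight $1$, for distinct $u,v\in V$, and relations
$$[t_{uv},t_{uw}+t_{vw}]=0,\qquad[t_{uv},t_{wz}]=0,\qquad t_{uv}=0\ \text{ if }uv\notin\G,$$
where different letters denote different vertices. Let $U(\G)$ be its quotient by additive torsion. These rings form a graph operad of augmented graded rings. The composition $\circ_v$ sends $t_{uv}$ to $\sum_{w\in V'}t_{uw}$ and keeps the other generators.

The groupoids $\PaB(K_V)$ form the operad of parenthesized braids. Its arrows are generated, under operadic and groupoid operations, by the braiding and the associativity arrow. An associator $\Phi$ defines an operad morphism $Z$ from it to the groups of units of the completed algebras $U(K_V)\otimes\Q$. This morphism sends the two generators to $e^{t_{12}/2}$ and $\Phi(t_{12},t_{23})$; see [BN] and [F, Chapters 6 and 10].

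Take $\Phi$ from Lemma \ref{assoc}. By (\ref{div}), the sets $1+\prod_{j\ge1}M(j)^{-1}U(\G)_j$ are groups and form a graph operad, which contains the two values above. We claim that $Z$ descends to a morphism of graph operads
$$Z:\PaB(\G)\longrightarrow 1+\prod_{j\ge1}M(j)^{-1}U(\G)_j .$$
The functor $\PaB(K_V)\to\PaB(\G)$ is bijective on objects. By general position it is surjective on arrows, and its kernel on a fundamental group is normally generated by meridians of the hyperplanes $x_u=x_v$ with $uv\notin\G$. The image of such a meridian under $Z$ is conjugate to $e^{t_{uv}}$, which becomes $1$ for the graph $\G$. So $Z$ descends. Compatibility with compositions and restrictions follows from surjectivity.

Let $\BB(\G)$ be the simplicial bar construction of the augmented ring $U(\G)$, with $r$-simplices $U(\G)^{\otimes r}$. It is a graph operad of simplicial abelian groups, and compositions add weights. Let $\BB^j$ be its part of weight $j$. The formula $(g_1,\dots,g_r)\mapsto Z(g_1)\otimes\dots\otimes Z(g_r)$ defines a morphism of graph operads with components
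$$Z_j:\Z[\N\PaB]\longrightarrow M(j)^{-1}\BB^j .$$

\begin{lemma}\label{bar}
The homology of $\BB^j(K_\pi)$ is free abelian and concentrated in degree $j$. The map $Z_j$ sends $H_j(X_2(K_\pi))$ isomorphically onto the subgroup $H_j(\BB^j(K_\pi))$ of $H_j(M(j)^{-1}\BB^j(K_\pi))$.
\end{lemma}

\begin{proof}
Put $X=X_2(K_\pi)$ and $U=U(K_\pi)$, and order $V$. By Arnold's theorem [A], $H^*(X;\Z)$ is the exterior algebra on classes $\omega_{uv}$, indexed by the edges, modulo the relations $\omega_{uv}\omega_{vw}+\omega_{vw}\omega_{wu}+\omega_{wu}\omega_{uv}=0$. It has a basis of monomials $\omega_{u_1v_1}\cdots\omega_{u_rv_r}$ with $u_i<v_i$ and $v_1<\dots<v_r$. This is a Poincar\'e--Birkhoff--Witt basis, so the algebra is Koszul over every field [P].

Its quadratic dual is given by the generators and relations of $U$. The Hilbert series of that dual is therefore the same over all fields, so no torsion was removed in defining $U$. By Koszulness, the homology of $\BB^j(K_\pi)$ over any field is concentrated in degree $j$ and has dimension $\rk H_j(X)$. The first assertion follows by universal coefficients.

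The normalized complex of $\BB^j$ vanishes above degree $j$ and equals $U_1^{\otimes j}$ in degree $j$. So $H_j(\BB^j)\subset U_1^{\otimes j}$. For a loop $g$, the linear term of $Z(g)$ is its class in $H_1(X)=U_1$. Hence $Z_j:H_j(X)\to U_1^{\otimes j}$ is, up to sign, dual to the $j$-fold cup product. The cup product is surjective, so this map is split injective. Its image lies in the subgroup $H_j(\BB^j)$ of the same rank, and must equal it.
\end{proof}

\subsection{The upper bound}

Let $Y_j$ be the normalized complex of $\T(M(j)^{-1}\BB^j)$. By (\ref{div}), $Y=\prod_jY_j$ is an operad of complexes, and the maps $Z_j$ give a morphism
\begin{equation}\label{toY}
\Ch(\T\N\PaB)\longrightarrow Y .
\end{equation}

The diagram $\Ch(\N\PaB)$ is local, and by Lemma \ref{bar} so is each $\BB^j$. Lemmas \ref{pure} and \ref{bar} show that $H_*(Y_j)$ is free abelian and concentrated in degree $j(d-1)$. They also show that the operad morphism $P\to H_*(Y)$ induced by (\ref{zig}) and (\ref{toY}) maps $P_j$ isomorphically onto $M(j)H_*(Y_j)$. It therefore extends to an isomorphism of operads $P^M\cong H_*(Y)$.

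Since compositions add weights, there are quasi-isomorphisms of operads
$$Y\longleftarrow\bigoplus_j\tau_{\ge j(d-1)}Y_j\longrightarrow H_*(Y)\cong P^M .$$
Together with (\ref{zig}) and (\ref{toY}) they give a morphism
\begin{equation}\label{F}
F:Q\longrightarrow P^M
\end{equation}
which induces the inclusion $P\subset P^M$ on homology. Thus $I_j(F)\subset M(j)^{-1}\Z$. Equality will follow from part 2) of Theorem \ref{main}.

Suppose that $R$ is torsion-free and $\lambda^j\in M(j)R$ for all $j$. Then $x/M(j)\mapsto x\otimes(\lambda^j/M(j))$ is an operad morphism $P^M\to P\otimes R$. Its composite with (\ref{F}) is a $\lambda$-formality. This proves sufficiency in Theorem \ref{ring}.

\section{Divided powers and the lower bound}

For an associator, the factor $k!$ in (\ref{val}) has a simple source. If $c$ is a non-constant coefficient of a group-like series, the shuffle relations express $c^k/k!$ as an integer combination of coefficients. A morphism of chain operads comes with no such relations. We recover a substitute for them from the compositions alone.

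In 4.1 and 4.2, $R$ is any commutative ring and $F$ is a $\lambda$-formality over $R$.

\subsection{Configurations with collisions}

We now identify $\R^d$ with the open unit disc $\DD$, and write $X(\G)$ and $O(\LL)$ for $X_d(\G)$ and $O_d(\LL)$. A \emph{folding} $\G\to\G'$ is a surjection of vertex sets which sends edges to edges. It induces a diagonal embedding $X(\G')\to X(\G)$.

\begin{lemma}\label{coll}
There are complexes $\D(\G)$, contravariant under foldings, and natural chain maps
$$\Ch(X(\G))\stackrel{\alpha}{\longleftarrow}\D(\G)\stackrel{\phi}{\longrightarrow}H_*(X(\G))\otimes R$$
such that $\alpha$ is a quasi-isomorphism. For $\G=K_\pi$, the map $\phi_*\alpha_*^{-1}$ is $x\mapsto x\otimes\lambda^j$ in degree $j(d-1)$.
\end{lemma}

\begin{proof}
\emph{The complexes.} Little discs act on configurations of points, so $W(V)=\Ch(\DD^V)$ is a left $Q$-module. Its bar resolution has $r$-simplices
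\begin{equation}\label{barres}
(Q\circ Q^{\circ r}\circ W)(V)=\bigoplus_\pi Q(\pi)\otimes\bigotimes_{B\in\pi}(Q^{\circ r}\circ W)(B),
\end{equation}
where $\pi$ runs over the partitions of $V$. The face $d_0$ refines $\pi$, and all other faces and degeneracies preserve it. So the summands with $\pi$ in a lower set $\LL$ form a simplicial subobject. Let $\D(\LL)$ be its total complex. Points placed in different discs are distinct, so the augmentation restricts to
$$\alpha:\D(\LL)\longrightarrow\Ch(O(\LL)).$$

Put $\D(\G)=\D(\LL_\G)$. A folding $f$ acts by pulling back the partitions at all levels of (\ref{barres}) and applying the diagonals $\DD^B\to\DD^{f^{-1}B}$ to the factors $W$. Preimages of independent sets are independent, and diagonals commute with the action of little discs. Hence $\D$ is a functor and $\alpha$ is natural.

\smallskip
\emph{The map $\alpha$ is a quasi-isomorphism.} We prove this for all lower sets, by induction on $|V|$. Let $\pi$ be maximal in $\LL$, put $\LL'=\LL\setminus\{\pi\}$, and consider
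$$\alpha_\pi:\D(\LL)/\D(\LL')\longrightarrow\Ch(O(\LL),O(\LL')).$$
For the one-block partition of a set $B$, write this map as
$$\alpha_B:\overline{\D}(B)\longrightarrow\overline W(B):=\Ch(\DD^B,\DD^B\setminus\DD),$$
where $\DD$ is embedded diagonally.

In the quotient $\D(\LL)/\D(\LL')$, the face $d_0$ keeps only the terms in which no block is subdivided. Since $Q(1)=\Z$, the underlying simplicial object is the tensor product of $Q(\pi)$ with the simplicial objects underlying the $\overline\D(B)$, $B\in\pi$. By Eilenberg--Zilber, $\alpha_\pi$ is thus identified up to quasi-isomorphism with the composite
$$Q(\pi)\otimes\bigotimes_{B\in\pi}\overline\D(B)\longrightarrow\Ch(C_d(\pi))\otimes\bigotimes_{B\in\pi}\overline W(B)\longrightarrow\Ch(O(\LL),O(\LL')).$$

The second arrow comes from the map $C_d(\pi)\times\prod_B\DD^B\to O(\LL)$. The stratum of $\pi$ is a closed submanifold of $O(\LL)$, isomorphic to the configuration space of $|\pi|$ distinct points. Its preimage is $C_d(\pi)\times\DD^\pi$, which maps to it by a homotopy equivalence. On the normal spaces $\bigoplus_B(\R^d)^B/\R^d$ the map is multiplication by the radii of the discs. By the Thom isomorphism the second arrow is a quasi-isomorphism.

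If $\pi$ has at least two blocks, the first arrow is a quasi-isomorphism by induction, since all complexes are torsion-free. Hence $\alpha$ is a quasi-isomorphism for every lower set which omits the one-block partition. The only other lower set consists of all partitions. For it, $\alpha$ is the augmentation of the whole bar resolution of $W$, which is a quasi-isomorphism. By the five lemma so is $\alpha_V$, and the induction is complete.

\smallskip
\emph{The map $\phi$.} For $\pi\in\LL_\G$ let $\iota_\pi:C_d(\pi)\to X(\G)$ put all points of a block at the centre of its disc. Denote all augmentations by $\epsilon$. Define $\phi$ to be zero for $r>0$, and for $r=0$ put
$$\phi\Bigl(q\otimes\bigotimes_Bw_B\Bigr)=\prod_B\epsilon(w_B)\cdot(\iota_\pi)_*F(q).$$
This is natural under foldings and vanishes on internal boundaries. It remains to check that $\phi d_0=\phi d_1$.

For $\rho\le\pi$, the composite
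$$C_d(\pi)\times\prod_{B\in\pi}C_d(\rho|_B)\longrightarrow C_d(\rho)\stackrel{\iota_\rho}{\longrightarrow}X(\G)$$
is homotopic to the first projection followed by $\iota_\pi$. The homotopy moves the points of each $B$ straight to the centre of its disc, which is allowed because $B$ is independent. As $F$ is an operad morphism and $\epsilon F=\epsilon$, we obtain
$$(\iota_\rho)_*F\bigl(q\circ(q_B)_B\bigr)=\prod_B\epsilon(q_B)\cdot(\iota_\pi)_*F(q).$$
This is the required identity.

Finally, take the discrete partition, with the centre of $\DD$ in every factor $W$. This gives a chain map $Q(V)\to\D(\G)$. Let $\iota:C_d(V)\to X(\G)$ be the map taking centres. On $H_*(Q(V))$, the maps $\alpha$ and $\phi$ induce $\iota_*$ and $\iota_*F_*$. For $\G=K_\pi$ the map $\iota$ has a section up to homotopy, obtained by placing the blocks in disjoint discs. So $\iota_*$ is surjective, and the last assertion follows.
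\end{proof}

\subsection{A trace computation}

\begin{lemma}\label{trace}
For all $n\ge2$ and $k\ge1$ we have $((n-1)!)^k\,\lambda^{k(n-1)}\in(n!)^k\,k!\,R$.
\end{lemma}

\begin{proof}
Let $X$ be the space of $n$ distinct ordered points in $\DD$, and put $h=(n-1)(d-1)$. Let $\G$ be the disjoint union of $k$ complete graphs on $n$ vertices. Then $X(\G)=X^k$, and the automorphism group of $\G$ is $G=S_n\wr S_k$. The top homology group $H=H_{kh}(X^k)$ is free of rank $((n-1)!)^k$. Let $\mathrm{Diag}\subset X^k$ be the set of tuples in which two entries lie in the same $S_n$-orbit.

Consider the foldings of $\G$ onto disjoint unions of $l<k$ complete graphs on $n$ vertices. They define a finite poset $\mathcal E$ of equivalence relations on the vertices of $\G$, with an action of $G$. The subspaces $X(\G/e)\cong X^l$, $e\in\mathcal E$, cover $\mathrm{Diag}$. They are cut out in $X^k$ by linear equations, so they are closed subpolyhedra. A non-empty intersection of them is again one of them, namely the one given by the join of the relations. Put
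$$\mathsf{Cone}=\mathrm{cone}\Bigl(\hocolim_{e\in\mathcal E}\D(\G/e)\longrightarrow\D(\G)\Bigr).$$
By Lemmas \ref{cover} and \ref{coll}, $\alpha$ induces a $G$-equivariant quasi-isomorphism
\begin{equation}\label{cone}
\mathsf{Cone}\longrightarrow\Ch(X^k,\mathrm{Diag}).
\end{equation}

We have $H_{kh}(X^l)=0$ for $l<k$. By naturality, the component of $\phi$ in degree $kh$ therefore vanishes on the image of each $\D(\G/e)$. So it extends by zero to an equivariant chain map
$$\bar\phi:\mathsf{Cone}\longrightarrow H\otimes R,$$
where the target is placed in degree $kh$.

By [BZ, Theorem 3.13], $X$ has an $S_n$-equivariant deformation retract which is a finite regular cell complex of dimension $h$ with a cellular action. Let $X_0$ be its barycentric subdivision, regarded as a simplicial set. The retraction takes $(X^k,\mathrm{Diag})$ to the corresponding pair $(X_0^k,\mathrm{Diag}_0)$ and is a $G$-homotopy equivalence of pairs. The group $S_n$ acts freely on $X_0$, so $G$ acts freely on the simplices of $X_0^k$ outside $\mathrm{Diag}_0$. The normalized relative chain complex $L$ of this pair thus consists of finitely generated free $\Z[G]$-modules, in degrees $0,\dots,kh$.

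Since $L$ is bounded and free, its map to $\Ch(X^k,\mathrm{Diag})$ lifts through (\ref{cone}) up to equivariant homotopy. Composing the lift with $\bar\phi$ gives an $R[G]$-linear map
$$u:L_{kh}\otimes R\longrightarrow H\otimes R .$$
As $X_0^k$ has dimension $kh$, the group $H$ is its group of top cycles. Passing to relative chains gives an $R[G]$-linear map $i:H\otimes R\to L_{kh}\otimes R$.

For $x\in H$, the lift of the cycle $i(x)$ represents the image of $\alpha_*^{-1}x$ in $H_{kh}(\mathsf{Cone})$. Lemma \ref{coll} therefore gives $ui=\lambda^{k(n-1)}\,\mathrm{id}$, and
$$((n-1)!)^k\,\lambda^{k(n-1)}=\mathrm{tr}_R(ui)=\mathrm{tr}_R(iu).$$
But $iu$ is an endomorphism of a finitely generated free $R[G]$-module. In an $R$-basis permuted freely by $G$, its diagonal entries are constant on orbits. So its trace is divisible by $|G|=(n!)^kk!$.
\end{proof}

\subsection{End of the proofs}

Fix $j$ and a prime $p\le j+1$. Apply Lemma \ref{trace} with $n=p$ and $k=\lfloor j/(p-1)\rfloor$. The integer $(p-1)!$ is invertible modulo every power of $p$, so (\ref{val}) gives
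$$\lambda^j\in p^{\,k+v_p(k!)}R=p^{\,v_p(M(j))}R .$$
These ideals are pairwise comaximal as $p$ varies. Hence $\lambda^j\in M(j)R$, and Theorem \ref{ring} is proved.

Now let $F$ be a formality morphism over a field $\kk$ of characteristic zero, and write $I_j=I_j(F)$. The groups $I_0$ and $I_1$ contain $1$. Let $\mu\in Q(2)$ represent the product. For $q\in Q(V)$ and $q'\in Q(V')$, the element $F(\mu(q,q'))$ is the product of $F(q)$ and $F(q')$. The product map $P(V)\otimes P(V')\to P(V\sqcup V')$ has an integral left inverse, induced by the two maps which forget points. It follows that $I_iI_j\subset I_{i+j}$.

Thus $R=\bigoplus_jI_j\hbar^j$ is a subring of $\kk[\hbar]$ containing $\hbar$. Multiplying the part of weight $j$ of $F$ by $\hbar^j$ gives an $\hbar$-formality over $R$. By Theorem \ref{ring} we have $\hbar^j\in M(j)R$, that is, $1/M(j)\in I_j$. This is part 2) of Theorem \ref{main}. Applied to (\ref{F}), it completes part 1).

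\section{Consequences and open questions}

\subsection{The $p$-adic radius of formality}

A $\lambda$-formality makes every $P$-algebra over $R$ into a $Q$-algebra, with the same product on homology and with the bracket multiplied by $\lambda$. Over the $p$-adic numbers we can say exactly how small $\lambda$ must be for such a universal quantization to be integral.

\begin{corollary}
Let $R$ be the valuation ring of a valued field extension of $\Q_p$, with $|p|=1/p$. For every $d\ge2$, a $\lambda$-formality over $R$ exists if and only if
$$|\lambda|\le p^{-p/(p-1)^2}.$$
\end{corollary}

Indeed, by (\ref{mink}) the ratio $v_p(M(j))/j$ is at most $p/(p-1)^2$ and tends to this value. The case $k=1$, $n=p$ of Lemma \ref{trace} is the familiar obstruction from the action of $S_p$. It gives only the weaker condition $|\lambda|\le p^{-1/(p-1)}$.

\subsection{Formality in a range}

\begin{corollary}
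1) The truncation of $\Ch(C_d)$ to arities $\le n$ is formal over $\Z[1/n!]$.

\noindent 2) {\rm([BH, Theorem A])} The operads $\Ch(C_d)\otimes\Fp$ and $P\otimes\Fp$ are connected by morphisms which are isomorphisms on homology in degrees $\le(p-2)(d-1)$.
\end{corollary}

Both parts follow from (\ref{F}), because $p$ divides $M(j)$ only when $p\le j+1$. For 1), the weights in arities $\le n$ are at most $n-1$. For 2), the operads $P^M\otimes\Fp$ and $P\otimes\Fp$ have the same quotient by the ideal of weights $\ge p-1$.

\subsection{Questions}

We do not know the optimal denominators in a single fixed arity: the lower bound in weight $k(p-1)$ uses $kp$ points. We also do not know the exact condition for a $\lambda$-formality to exist over a ring with torsion.

Finally, one can forget the symmetric groups. The upper bound remains valid, but Section 4 does not apply. Salvatore [S] showed that $C_2$ is not formal over $\mathbb F_2$ even as a non-symmetric operad. The optimal denominators in that setting are not determined here.

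\bigskip
\noindent{\bf Mathematics Subject Classification (2020):} 18M75, 55P48, 55R80.\\
{\bf Keywords:} little discs operads, formality, associators, Minkowski numbers.

\end{document}
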